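\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Ann}{\mathbb A}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\sB}{\mathsf B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{One-arm exponents for planar Gaussian fields close to the free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
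We study level-set percolation of smooth planar Gaussian fields with covariance decaying like $|x|^{-a}$. We show that, as $a\to0$, the critical one-arm probability decays with exponent $a/2-\sqrt{\pi/8}\,a^{3/2}+o(a^{3/2})$, and the percolation probability vanishes with exponent $1-\sqrt{\pi a/2}+o(\sqrt a)$. Both are strictly below the values $a/2$ and $1$ known for the metric-graph Gaussian free field. For small $a$, this proves an inequality conjectured by Muirhead and disproves the conjectured equality.
\end{abstract}

\maketitle

\section{Introduction}

The level sets of a Gaussian field with covariance decaying like $|x|^{-a}$ form a basic model of percolation with long-range dependence. For small $a$, the correlations are expected to change the critical exponents \cite{WH}. The main source of exact values is the Gaussian free field (GFF) on a transient metric graph, which can be analyzed through Lupu's two-point formula \cite{Lupu} and exploration martingales \cite{DW}. There the percolation probability vanishes linearly at the critical level, and in low dimensions the critical one-arm probability has order $R^{-a/2}$ \cite{DPR1,DPR2,CD}.

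It is natural to ask whether these values survive without the metric graph. Their universality in dimensions $d>2$ was proposed, with numerical support, in \cite{CDPR}. For smooth, positively correlated planar fields, Muirhead \cite{Mui} conjectured that the one-arm exponent is at most $a/2$, with equality for all sufficiently small $a$. The two-dimensional GFF is the borderline case $a=0$. Bi, Gao and Li \cite{BGL} proved that its discrete and metric-graph one-arm probabilities both have order $(\log N)^{-1/2}$, and that their difference has this order too.

We show that, in the plane, a discrepancy of this kind changes the exponent once $a$ is positive, and we compute the change to leading order.

\subsection*{Notation}
We write $B(x,r)$ for the open Euclidean disc, $B_r=B(0,r)$, and $\Ann(x;r,r')=\{y:r\le|y-x|\le r'\}$. Fix a smooth radial function $q\ge0$, supported in $B_1$, with $\int q^2=1$. Let $W$ be white noise on $\R^2\times(0,\infty)$ with intensity $dy\,du/u$. For $a>0$ and $0<s<t\le\infty$, set
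\[
f_{s,t}(x)=\int_{\R^2\times(s,t)}u^{-1-a/2}q\Big(\frac{x-y}{u}\Big)W(dy,du),\qquad \varphi=f_{1,\infty}.
\]
The field $\varphi$ is smooth, stationary, isotropic and positively correlated, and
\[
\E[\varphi(0)\varphi(x)]=\int_1^\infty u^{-a}(q*q)(x/u)\,\frac{du}u=c_a|x|^{-a}\qquad(|x|\ge2).
\]
Up to an additive constant, this covariance tends to $-\log|x|$ as $a\to0$. Scale mixtures of this type are the setting of \cite{Mui}, and their critical level is $0$. Define
\[
\pi(R)=\P\big[B_1\overset{\varphi>0}{\longleftrightarrow}\partial B_R\big],\qquad
\theta(h)=\P\big[B_1\overset{\varphi>h}{\longleftrightarrow}\infty\big].
\]

\subsection*{Results}
Our main result concerns the critical one-arm probability.

\begin{theorem}\label{thm:arm}
Let $\mu(a)=a/2-\sqrt{\pi/8}\,a^{3/2}$. For every $\eps>0$ there is $a_0=a_0(\eps,q)>0$ such that, for $0<a<a_0$ and all $R\ge2$,
\[
c\,R^{-\mu(a)-\eps a^{3/2}}\le\pi(R)\le C\,R^{-\mu(a)+\eps a^{3/2}},
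\]
where $c,C>0$ depend only on $a,\eps,q$.
\end{theorem}

In particular, $R^{a/2}\pi(R)$ grows polynomially when $a$ is small. Thus Muirhead's inequality holds in this range, and the conjectured equality is false. The coefficient $\sqrt{\pi/8}$ does not depend on $q$. The same analysis applies off the critical level.

\begin{theorem}\label{thm:theta}
Let $\beta(a)=1-\sqrt{\pi a/2}$. For every $\eps>0$ there is $a_0=a_0(\eps,q)>0$ such that, for $0<a<a_0$ and all $h\in(-1,0)$,
\[
c\,|h|^{\beta(a)+\eps\sqrt a}\le\theta(h)\le C\,|h|^{\beta(a)-\eps\sqrt a},
\]
where $c,C>0$ depend only on $a,\eps,q$.
\end{theorem}

So the mean-field bound $\theta(h)\ge c|h|$ holds for small $a$, and is not sharp. For comparison, \cite{Mui} proves $\pi(R)\ge cR^{-1/2}$ and $\theta(h)\ge c|h|^{1/\gamma}$ for $\gamma<a\wedge1$. We do not prove that the exponents exist for fixed $a$, and we do not treat Muirhead's inequality for general $a$.

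\subsection*{Proof strategy}
In the time $\log(1/r)$, the normalized coarse field $S=r^{a/2}f_{r,\infty}(0)$ is an Ornstein--Uhlenbeck process, $dS=-\frac a2S\,dt+dB$. Follow the positive cluster of $\partial B_R$ inwards. It survives while $S$ is large, and it is stopped by a nodal loop when $S$ is of order one. Killing $S$ at $0$ would give the exponent $a/2$. Killing it at $-\lambda$ gives $\frac a2(1-\lambda\sqrt{2a/\pi}+o(\sqrt a))$. We prove that the mean of $S$ when the cluster stops tends to $-\pi/2$ as $a\to0$, and that this mean is all that matters.

The number $\pi/2$ is the height gap constant of Schramm and Sheffield \cite{SS1,SS2}. Their discrete argument relies on the Markov property of the lattice GFF. Our fields are not Markov, and we need an estimate that is uniform over arbitrarily many smaller scales, so we argue differently. The harmonic extension of the field from a cluster is a bounded martingale along Brownian motion, so it is almost constant across most scales. On the other hand, an independent piece of cluster can be attached at most scales at bounded cost. This forces the boundary value to be deterministic. An exact Markov identity for a dual field then determines its value.

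Several ingredients adapt earlier ideas. The multiscale use of the OSSS inequality follows \cite{DM,Mui}. Our four-arm estimate is in the spirit of \cite{AKN}. The local modifications at many good scales are modeled on \cite{AG,GM}, and the one-step Loewner expansion is from \cite{LSW}.

\subsection*{Organization}
Section \ref{sec:prelim} collects the Gaussian tools. Section \ref{sec:cross} proves crossing and arm estimates that are uniform as $a\to0$. Section \ref{sec:gap} establishes the height gap, and Section \ref{sec:arm} proves Theorems \ref{thm:arm} and \ref{thm:theta}.

\section{Preliminaries}\label{sec:prelim}

We always take $a$ small. Constants, including those implicit in $\lesssim$, may depend on $q$ and on parameters declared fixed. Unless stated otherwise, they do not depend on $a$ or on the cutoff $\iota$ below. Almost surely, the zero sets we consider consist of disjoint smooth curves, which we call \emph{nodal}.

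\subsection{Brownian motion}
Let $X$ be a planar Brownian motion, independent of $W$, with law $P_z$ and expectation $E_z$. When a closed set is specified, $\tau_r$ is the first time $X$ is within distance $r$ of it. We use Beurling's estimate: if a connected set crosses $\Ann(x;r,r')$, then $X$ crosses this annulus without touching the set with probability $O(\sqrt{r/r'})$. For this and other facts on conformal maps, see \cite{Law}.

\subsection{The field across scales}
Let $0<\iota\le1/2$, and let $g$ be deterministic and smooth, with $\|\nabla g\|_{C^4(B_2)}\le M$. We call $f=f_{\iota,1}+g$, restricted to $B_2$, a \emph{local field} with cutoff $\iota$ and bound $M$. We write $f_s=f_{s,1}+g$.

Let $\F(x,r)$ be generated by the noise outside $B(x,3r)\times(0,r)$. The field outside $B(x,4r)$ is $\F(x,r)$-measurable. For dyadic $r$, put
\[
U(x,r)=r^{a/2}\sup_{r/2\le s\le r}\|f_{s,r}(x+r\,\cdot)\|_{C^5(B_1)},\qquad
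G(x,r)=Mr+\sum_{l\ge1,\ 2^lr\le1}2^{-l/2}U(x,2^lr).
\]
For the fields $f_{\iota,\infty}$ we use the same notation, with $M=0$, any $r$, and the sum over all $l\ge1$. The variable $U(x,r)$ is independent of $\F(x,r)$, is $\F(x,r/2)$-measurable, and has uniformly Gaussian tails. Also,
\begin{equation}\label{eq:G}
G(x,r/2)\le2^{-1/2}\big(G(x,r)+U(x,r)\big).
\end{equation}
By scaling, \emph{given $\F(x,r)$, the field $r^{a/2}f(x+r\,\cdot)$ is a local field with cutoff $\iota/r$ and bound $CG(x,r)$.}

\begin{lemma}\label{lem:scales}
Let $f$ be a local field and $x\in B_{3/2}$. Write $\F_j=\F(x,2^{-j})$ and $G_j=G(x,2^{-j})$, and let $j$ range over $j_0\le j<j_0+n$.
\begin{enumerate}
\item $\E\exp(\sum_jG_j)\le\exp(Cn+CM2^{-j_0})$.
\item Fix $A,\eta,\ell,M$. There are $K,p>0$ with the following property. If events $E_j\in\F_{j+\ell}$ satisfy $\P[E_j\mid\F_{j-\ell}]\le p$ on $\{G_{j-\ell}\le K\}$, then $\P[\sum_j\one_{E_j}\ge\eta n]\lesssim e^{-An}$.
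\end{enumerate}
\end{lemma}
\begin{proof}
Apart from the terms $M2^{-j}$, the sum in (1) is a combination of the independent variables $U(x,2^{-i})$, with bounded coefficients whose sum is $O(n)$. This gives (1). For large $K$, it follows that at most $\eta n/2$ indices have $G_{j-\ell}>K$, except with probability $O(e^{-An})$. Along each residue class modulo $2\ell$, the events $E_j\cap\{G_{j-\ell}\le K\}$ are dominated by independent events of probability $p$.
\end{proof}

\subsection{Cameron--Martin shifts}
For a square-integrable function $v(y,u)$, the translate of an event $E$ by $v$ has probability
\begin{equation}\label{eq:CM}
\P[E+v]=\E\big[e^{-W(v)-\|v\|^2/2}\one_E\big].
\end{equation}
Thus a shift of bounded norm preserves uniform positivity of probabilities, and any shift changes probabilities by at most $\|v\|$.

Let $\kappa_r$ be the probability density proportional to $\int_{r/2}^ru^{-3}q(\cdot/u)\,du$. It is radial and supported in $B_r$. A suitable multiple of $u^{a/2-1}\psi(y)\one_{\{r/2<u<r\}}$ is a shift that
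\begin{equation}\label{eq:bump}
\text{adds $\kappa_r*\psi$ to the field and has norm of order $r^{a/2-1}\|\psi\|_2$.}
\end{equation}

\begin{lemma}\label{lem:shift}
Let $\psi\in C^5$ be supported in a fixed disc $B_L$. There is a shift of norm $O(\|\psi\|_{C^5})$, supported in $B_{L+2}\times(\iota,1)$, which for each $s\in[\iota,1]$ adds to $f_{s,1}$ a function within $O(s^3\|\psi\|_{C^5})$ of $\psi$ in $C^1$.
\end{lemma}
\begin{proof}
Put $\psi_0=\psi$ and $\psi_{k+1}=\psi_k-\kappa_{2^{-k}}*\psi_k$. Then $\|\psi_{k+1}\|_{C^m}$ is at most $2\|\psi_k\|_{C^m}$, and at most $C4^{-k}\|\psi_k\|_{C^{m+2}}$. Using the second bound in the last two steps gives $\|\psi_k\|_{C^1}\lesssim8^{-k}\|\psi\|_{C^5}$. Now add the functions $\kappa_{2^{-k}}*\psi_k$ with $2^{-k-1}\ge\iota$, using \eqref{eq:bump}.
\end{proof}

\subsection{The dual field}
Define $f^*_s$ like $f_{s,\infty}$, with $a$ replaced by $-a$ and with the same noise. Only differences of its values converge, and we use only these. The powers of $u$ cancel in its covariance with $f_{\iota,\infty}$. Hence, for $s\ge\iota$, the covariance of $f_s^*(x)$ and $f_{\iota,\infty}(y)$ is $-\log|x-y|$, up to an additive constant, whenever $|x-y|\ge2s$.

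For a bounded open set $D$, a point $z$ and $\eps\ge4\iota$, let
\[
\xi_\eps(D,z)=f^*_{\eps/4}(z)-E_z\big[f^*_{\eps/4}(X_{\tau_\eps})\big],
\]
where $\tau_\eps$ refers to $D^c$. By harmonicity of the logarithm, this variable is independent of $f_{\iota,\infty}$ on the $\eps/2$-neighborhood of $D^c$.

A random open set $D$ is a \emph{stopping domain} if, for every deterministic open $O$, the event $\{\overline O\subset D\}$, and $D$ itself on this event, are determined by $f_{\iota,\infty}$ on $O^c$. A random variable is \emph{determined outside $D$} if the same holds for it.

\begin{lemma}\label{lem:markov}
Let $D'\subset D$ be stopping domains in a fixed bounded set. Let the point $z$ and the event $E$ be determined outside $D$. Let $\xi$ be an average of $\xi_\eps(D,z)$ over finitely many $\eps$, and let $\xi'$ be the same average for $D'$. Then
\[
\E[\xi;E]=\E[\xi';E]=0,\qquad\E[(\xi-\xi')^2;E]=\E[\mathsf v;E],
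\]
where $\mathsf v$ is the variance of $\xi-\xi'$ computed with $D,D',z$ frozen.
\end{lemma}
\begin{proof}
Replace $z$ by a point of a fine grid. Replace the sets $\{\dist(\cdot,D^c)>\eps\}$, and their analogues for $D'$, by the unions of the grid squares whose closures they contain. The event that $E$ holds and that the objects associated with $D$ take given values is independent of $\xi$. If we also specify those associated with $D'$, the event is independent of $\xi'$. This computes the first moments and $\E[\xi^2;E]$, $\E[\xi'^2;E]$.

For the cross term, write $\xi=c\xi'+\xi''$ with $\xi''$ uncorrelated with $\xi'$. By Gaussianity, $\xi'$ is jointly independent of $\xi''$ and of the field that determines the event. So the cross term is also computed by the frozen covariance. Let the mesh tend to zero, using dominated convergence.
\end{proof}

If $z$ is deterministic and $B(z,3r)\subset D$ on $E$, we may replace $f^*_{\eps/4}(z)$ by $f_r^*(z)$ in the identity $\E[\xi;E]=0$. Indeed, their difference is centered and independent of the field outside $B(z,2r)$.

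Finally, $f^*$ is close to the original field. Suppose $an\le1$. Comparing the weights $u^{a/2}$ and $u^{-a/2}$ on each dyadic layer gives, for $x,x'\in B_1$ and $s,s'\in[2^{-2n-2},1]$,
\begin{equation}\label{eq:dual}
\big|f_s^*(x)-f_{s'}^*(x')-f_{s,\infty}(x)+f_{s',\infty}(x')\big|\lesssim a\big(G(0,1)+\Upsilon\big),
\end{equation}
where $\Upsilon$ is independent of $\F(0,1)$ and has $L^p$ norm $O(n^3)$ for each fixed $p$.

\section{Crossing and arm estimates}\label{sec:cross}

In this section we only use the bound $|\nabla g|\le M$, and no higher derivatives of $g$.

K\"ohler-Schindler and Tassion \cite[Theorem 1]{KT} prove the following. For every positively associated bond percolation on $\Z^2$ that is invariant under the lattice symmetries, the probability of crossing a rectangle the long way is at least a homeomorphism of $[0,1]$, depending only on the aspect ratio, applied to the probability of crossing it the short way. The fields $f_{s,t}$ are positively associated \cite{Pitt}, and by symmetry they have a positive crossing of a square with probability $1/2$. Declare an edge of a fine lattice open when $f_{s,t}>0$ along it, and let the mesh tend to zero. We obtain
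\begin{equation}\label{eq:RSW}
\P[\{f_{s,t}>0\}\text{ crosses }Q\text{ lengthwise}]\ge c
\end{equation}
for every rectangle $Q$, with $c>0$ depending only on its aspect ratio.

\subsection{Two arms}
\begin{lemma}\label{lem:two}
There is $\alpha\in(0,1)$ such that the following holds for every local field, $x\in B_{3/2}$ and $\iota\le r<r'\le1/4$. The probability that $\Ann(x;r,r')$ is crossed both by a path in $\{f\ge-1\}$ and by a path in $\{f\le1\}$ is $O\big(((1+M)r/r')^\alpha\big)$.
\end{lemma}
\begin{proof}
Reducing $r'$, we may assume $Mr'\le1$. Consider the $n$ dyadic scales $u\in[2r,r'/2]$. Condition on $\F(x,u)$, and suppose $G(x,u)\le K$. If $f_u(x)\ge0$, then \eqref{eq:RSW}, positive association and a shift \eqref{eq:bump} give a circuit in $\Ann(x;u,2u)$ on which $f>1$, with probability at least $c_K$. If $f_u(x)<0$, they give one on which $f<-1$. Either circuit excludes our event, and its existence is $\F(x,u/4)$-measurable. By Lemma \ref{lem:scales}(1), for large $K$, at least $3n/4$ scales have $G\le K$, except with probability $O(e^{-n})$. Using alternate scales, we obtain the bound $O(e^{-n})+2(1-c_K)^{n/4}$.
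\end{proof}

\subsection{Crossing levels}
From now on we assume $a\le\alpha\wedge\frac1{10}$.

\begin{proposition}\label{prop:cross}
For every fixed rectangle $Q$ and all $y\ge0$,
\[
\P[\{f_{\iota,1}>-y\}\text{ does not cross }Q\text{ lengthwise}]\lesssim e^{-cy}.
\]
\end{proposition}
\begin{proof}
It suffices to treat $Q=[-2,2]\times[-1,1]$. Other rectangles follow by gluing smaller copies, since for fixed $r$ the supremum of $|f_{r,1}|$ on a bounded set has Gaussian tails.

Restrict the field to a fine square lattice, and call a site open when the field there is at least $h$. Let $T$ be the largest $h$ for which $Q$ has an open horizontal crossing. Define $T'\le T$ in the same way for $Q'=[-u,u]\times[-u',u']$, where $(u,u')$ is independent and uniform on $[2,3]\times[\frac12,1]$. Divide the noise into blocks, each being a dyadic square of side $2^{-k}$ times the scales in $(2^{-k-1},2^{-k})\cap(\iota,1)$.

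We determine $\{T'\ge h\}$ by repeatedly revealing a site with two properties. It lies on the left side or neighbors a revealed open path from that side. It also lies on the top side or $*$-neighbors a revealed closed $*$-path from that side. Such an unrevealed site exists until an open horizontal or a closed vertical crossing has been found. Indeed, the outer boundary of the revealed open cluster of the left side contains a vertical $*$-crossing, and we take its first unrevealed site.

Lemma \ref{lem:two}, with $g=-h$, shows that a block $b$ of scale $2^{-k}$ is queried with probability
\[
\delta_b\lesssim\E\big[1\wedge\big(2^{-k}/\dist(b,\partial Q')\big)^\alpha\big]\lesssim2^{-\alpha k},
\]
uniformly in $h$, once the lattice is fine enough.

We use the two-function OSSS inequality \cite{OSSS}, whose proof applies to any product probability space. If an algorithm determines an indicator $F'$, then every indicator $F$ satisfies $|\mathrm{Cov}(F,F')|\le\sum_b\delta_b\P[F\ne F^{(b)}]$, where $(b)$ denotes resampling of $b$. For $h\le-1$, \eqref{eq:RSW} gives
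\[
\mathrm{Cov}(\one_{T\ge h},\one_{T'\ge h})=\P[T<h]\,\P[T'\ge h]\ge c\,\P[T<h].
\]
Integrate over $h\le-y$, where $y\ge1$, and write $T_y=T\wedge(-y)$. The Gaussian $L^1$ Poincar\'e inequality \cite{Pis} gives
\[
\int_{-\infty}^{-y}\P[T<h]\,dh\lesssim\sum_b\delta_b\,\E|T_y-T_y^{(b)}|\lesssim\sum_b\delta_b\,\E|\nabla_bT_y|.
\]
Almost everywhere, the gradient of $T$ is the gradient of the field at one site. That site is affected by boundedly many blocks of each scale $2^{-k}$, each with standard deviation $O(2^{ak/2})$. So the last sum is $O(\sum_k2^{(a/2-\alpha)k})\P[T<-y]=O(\P[T<-y])$. This differential inequality gives exponential decay. Let the mesh tend to zero.
\end{proof}

Let $Y(x,r)$ be the infimum of those $y\ge0$ for which $\Ann(x;r,2r)$ contains a circuit in $\{f>f_r(x)-yr^{-a/2}\}$ and a circuit in $\{f<f_r(x)+yr^{-a/2}\}$. It is $\F(x,r/4)$-measurable. For $r\ge2\iota$, Proposition \ref{prop:cross} gives
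\begin{equation}\label{eq:Y}
\E[e^{cY(x,r)}\mid\F(x,r)]\lesssim e^{G(x,r)}.
\end{equation}
Intersecting a crossing with these circuits shows that
\begin{equation}\label{eq:pin}
\begin{aligned}
r^{a/2}f_r(x)&\ge-Y(x,r)&&\text{if a positive path crosses }\Ann(x;r,2r),\\
r^{a/2}|f_r(x)|&\le Y(x,r)&&\text{if a nodal arc crosses it.}
\end{aligned}
\end{equation}

A set carries a positive \emph{net} of mesh $r$ if all $2r\times r$ and $r\times2r$ rectangles in it with corners in $r\Z^2$ are crossed lengthwise by positive paths. Negative nets are defined likewise. By Proposition \ref{prop:cross} and \eqref{eq:bump}, if $g$ is bounded and $\iota$ is small, two fixed disjoint compact sets carry a positive and a negative net of any fixed mesh with uniformly positive probability.

\subsection{Four arms}
Call $x$ a $(\delta,\rho)$-\emph{four-arm point} if, within $\overline B(x,\rho)$, two distinct components of the same sign join $B(x,\delta)$ to $\partial B(x,\rho)$. This holds whenever two distinct nodal crosscuts of $B(x,\rho)$ meet $B(x,\delta)$.

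\begin{proposition}\label{prop:four}
Fix $\rho\le1/2$ and $M$. With probability tending to one as $\delta\to0$, uniformly over local fields with $\iota\le\delta/2$, the $(\delta,\rho)$-four-arm points in $B_1$ can be covered by $\delta^{-1/8}$ discs of radius $\delta^{1/2}$.
\end{proposition}
\begin{proof}
By symmetry and covering, it suffices to work in one fixed disc, and to consider points near its center whose $\delta$-neighborhood meets two positive components touching its boundary. We take the disc $B_1$ and points in $B_{1/8}$. Other discs only change constants.

For $s\in[\frac14,\frac12]$, let $Z_s$ count the positive components in $\overline B_1$ that meet both $\partial B_1$ and $\overline B_s$. Raising the field inside $B_s$ cannot increase $Z_s$, since it can only merge these components.

\smallskip\noindent\emph{Step 1: pivotal discs.}
For dyadic $r$ and $x\in(r/8)\Z^2$, let $v_x$ be the shift adding $\beta_x=r^{-a/2}\kappa_r*\one_{B(x,3r)}$. Its norm is of order one. Let $E$ be an event increasing in the values of $f$ in $B_s$. We claim that, for fixed $K$ and $r\le t/100$,
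\begin{equation}\label{eq:piv}
\sum_{x\in B_{s-t}}\P\big[f\notin E,\ f+3K\beta_x\in E,\ |W(v_x)|\le K\big]\lesssim r^{-a/2}/t.
\end{equation}
Given the noise orthogonal to $v_x$, the event $E$ is a half-line in the variable $W(v_x)$. On the event in \eqref{eq:piv}, its endpoint is bounded. So the summand is at most a constant times the derivative at zero of $\eps\mapsto\P[f+\eps\beta_x\in E]$. By \eqref{eq:CM}, such derivatives are linear in the added function. They are also monotone in it, within $B_s$. Finally, $\sum_x\beta_x\lesssim r^{-a/2}\kappa_{t/4}*\one_{B_{s-t/2}}$, and the derivative in this last direction is $O(r^{-a/2}/t)$ by \eqref{eq:bump}.

Call $(x,r)$ \emph{good} if $Y(x,r)+|W(v_x)|\le K$. Let $n(x,r)$ count the positive components touching $\partial B_1$ that meet $B(x,r)$. If $(x,r)$ is good and $n(x,r)\ge1$, then by \eqref{eq:pin} the field $f+3K\beta_x$ has a positive circuit in $\Ann(x;r,2r)$. This merges all $n(x,r)$ components. Sum \eqref{eq:piv} over the events $\{Z_s<k\}$, $k\le m$, and over dyadic $r\in[2\delta,\delta^{0.99}]$. We get
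\begin{equation}\label{eq:merge}
\E\Big[\sum_{(x,r)\text{ good},\ x\in B_{s-t}}(n(x,r)-1)^+\,;\ Z_s\le m\Big]\lesssim\frac{m\,\delta^{-a/2}\log(1/\delta)}t.
\end{equation}
By Lemma \ref{lem:scales}(2) and a union bound over a grid, we can fix $K$ so that the following holds with probability $1-O(\delta)$: every point of $B_{1/2}$ is within $r/4$ of $x$ for some good $(x,r)$ in this range of scales.

\smallskip\noindent\emph{Step 2: tightness of $Z_{1/4}$.}
On this covering event, every component counted by $Z_{s-2t}$ meets good discs centered in $B_{s-t}$ whose radii sum to at least $ct$. The radii of all the discs sum to $O(1/\delta)$. Take $\delta=C/(tk)$, with $C$ large. If $Z_{s-2t}\ge k$, the sum in \eqref{eq:merge} is then at least $ctk\delta^{-0.99}$. With $t=k^{-1/10}$ and $m=k^{3/2}$, we obtain
\[
\P[Z_{s-2t}\ge k]\le\P[Z_s>k^{3/2}]+O(k^{-1/10})
\]
for large $k\le\iota^{-1.1}$. The last restriction ensures $\delta\ge2\iota$. For $k>\iota^{-1.1}$, the Kac--Rice formula bounds the expected number of zeros on $\partial B_1$ by $O(1/\iota)$, so $\P[Z_s\ge k]\lesssim k^{-1/11}$. Iterating $k\mapsto k^{3/2}$ proves $\P[Z_{1/4}\ge k]\lesssim k^{-1/11}$.

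\smallskip\noindent\emph{Step 3: conclusion.}
On the covering event, each of our points lies in a good disc with $n(x,r)\ge2$. Apply \eqref{eq:merge} with $s=1/4$, $t=1/16$ and $m=\delta^{-1/20}$. With probability tending to one, there are at most $\delta^{-1/9}$ such discs.
\end{proof}

\section{The height gap}\label{sec:gap}

In this section $a,\iota\to0$, and $o(1)$ refers to this limit. We consider local fields with $\|g\|_{C^5(B_2)}\le M$, where $M$ is fixed, and all statements are uniform in $g$. Put
\[
n=\Big\lfloor\tfrac1{10}\log_2\min(1/a,1/\iota)\Big\rfloor.
\]
For a closed set $\mathsf A$ and a bounded function $\chi$, define
\begin{equation}\label{eq:H}
H_{\mathsf A}[\chi](z)=\frac1n\sum_{j=n+1}^{2n}E_z\big[(\chi f_{2^{-j-2}})(X_{\tau_{2^{-j}}})\big].
\end{equation}
This function is harmonic at distance more than $2^{-n}$ from $\mathsf A$. It measures the field on the side from which Brownian motion arrives. When $X$ hits a nodal arc, $\sgn$ denotes the sign of $f$ on that side.

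\begin{proposition}\label{prop:gap}
Fix $\rho>0$ and a continuous $\chi$ compactly supported in $B_1$. Let $\N$ be any random closed set consisting of $\partial B_1$ and finitely many nodal arcs or loops. Assume that those meeting a fixed neighborhood of $\supp\chi$ have diameter at least $\rho$, and that there is at most one endpoint in $B_1$. Then, with $\lambda=\pi/2$,
\begin{equation}\label{eq:gap}
\sup_{z\in B_1:\ \dist(z,\N)\ge\rho}\Big|H_\N[\chi](z)-\lambda E_z[\chi(X_{\tau_0})\sgn]\Big|\longrightarrow0\quad\text{in probability}.
\end{equation}
\end{proposition}

We first prove \eqref{eq:gap} with some bounded deterministic $\lambda=\lambda(a,\iota)$, and then identify its limit.

\subsection{An a priori bound}
\begin{lemma}\label{lem:bound}
There is a random variable $K_*$, with $\P[K_*>y]\le e^{C(n+M)-cny}$ for all $M$ and $y$, such that the following holds. Let $|\chi|\le1$ be supported in $B_{3/2}$. Suppose that the points of $\mathsf A$ within $2^{2-n}$ of $\supp\chi$ that can be hit from $z$ lie on nodal arcs of diameter at least $2^{-n/2}$. Then \eqref{eq:H}, with absolute values inside the expectations, is at most $K_*$.
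\end{lemma}
\begin{proof}
Given the path up to $\tau_{2^{-j}}$, the point $X_{\tau_0}$ lies within $3\cdot2^{-j}$ of $X_{\tau_{2^{-j}}}$ with probability at least $c$. So it suffices to bound
\[
\frac1n\sum_j\sup_{B(w,3\cdot2^{-j})}|f_{2^{-j-2}}|,
\]
uniformly over points $w$ on such arcs. Let $x\in2^{-2n-2}\Z^2$ be nearest to $w$, and put $r=2^{2-j}$. Since $r^{-a/2}\le2$, \eqref{eq:pin} bounds the $j$th term by a constant times $Y(x,r)+G(x,r)+\sup_{B(x,r)}|f_{r/16,r}|$. By \eqref{eq:Y}, Lemma \ref{lem:scales}(1) and H\"older's inequality over residue classes of $j$, a small multiple of the sum has exponential moment at most $e^{C(n+M)}$. Take a union bound over the $O(16^n)$ choices of $x$.
\end{proof}

Fix a constant $K\ge1$, independent of $M$, such that $\P[K_*>K]\to0$. The strong Markov property gives a useful comparison. Suppose two configurations both satisfy $K_*\le K$, and they differ only in a region whose $2^{-n}$-neighborhood is reached before $\tau_0$ with $P_z$-probability $p$. Then
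\begin{equation}\label{eq:compare}
\text{their values of \eqref{eq:H} at $z$ differ by at most $2Kp$.}
\end{equation}

\subsection{The boundary value is deterministic}
Fix a disc $\sB\subset B_{3/2}$, and write $\frac12\sB$, $\frac13\sB$ for the concentric smaller discs. Let $\A$ be the union of $\partial\sB$ and the closures of the positive components in $\overline\sB$ touching $\partial\sB$. Put $H=H_\A[\one_{\frac12\sB}]$. Let $p(z)$ be the $P_z$-probability of visiting the complement of $\frac13\sB$ before hitting $\A$.

\begin{lemma}\label{lem:const}
There is $\lambda=\lambda(a,\iota)\in[-K,K]$, not depending on $\sB$, $g$ or $z$, such that for all fixed $z\in\sB$ and $\rho,\eta>0$,
\[
\P\big[\dist(z,\A)\ge\rho,\ |H(z)+\lambda|>2Kp(z)+\eta\big]\to0.
\]
\end{lemma}
\begin{proof}
Fix a small $\eta$. Choose $L\ge10^6$ large and $\delta_1>0$ small, depending only on $\eta$, so that the two Beurling errors in Step 4 are at most $\eta/10$. We use the scales $r=2^{-j}$, $J\le j<2J$, where $J$ is large and is fixed before $a,\iota\to0$. On these scales $r^{-a/2}\to1$.

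\smallskip\noindent\emph{Step 1: a reference value.}
Given a point $y$ and a unit vector $e$, let $\mathcal G$ be the event that $f_{\iota,r}$ has a positive circuit in $\Ann(y;(100-\delta_1)r,100r)$ and a negative circuit in $\Ann(y;100r,(100+\delta_1)r)$. Using nets, $\P[\mathcal G]\ge c(\delta_1)$. On $\mathcal G$, let $\Gamma$ be the closure of the outermost positive cluster containing a circuit of the first kind. Put
\[
z'=y+(100+2\delta_1)re,\qquad\Xi=H_\Gamma[1](z'),
\]
where $\Xi$ is computed with the field $f_{\iota,r}$. Let $b(r)$ be a conditional median of $\Xi$ given $\mathcal G$. It does not depend on $y,e,\sB,g$ or $z$, and eventually $|b(r)|\le K$.

Start $X$ at $z$, and let $\tau=\tau_{Lr}$, relative to $\A$. Define
\[
\mathcal D_j=\big\{\dist(z,\A)\ge\rho,\ X[0,\tau]\subset\tfrac13\sB,\ |H(X_\tau)-b(r)|>\eta\big\}.
\]
We will prove that, for all large $J$,
\begin{equation}\label{eq:goal}
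\limsup_{a,\iota\to0}\frac1J\sum_j\P[\mathcal D_j]\le\eta^2/5.
\end{equation}
On $\mathcal D_j$, let $w\in\A$ be closest to $X_\tau$, and let $x\in r\Z^2$ be closest to $w$. Choose $e$ from a fixed finite set, within $10^{-6}$ of the direction of $X_\tau-w$, and put $y=x+10^4re$. The disc $B(X_\tau,Lr)$ is disjoint from $\A$ and contains $B(y,2000r)$.

\smallskip\noindent\emph{Step 2: good points.}
For a small dyadic $\delta$, put $r'=2^{-10}\delta r$. Call $x\in r\Z^2$ \emph{good} if the following hold.
\begin{enumerate}
\item[(a)] Some circle centered at $x$, with radius in $[20r,40r]$, contains no $(10\delta r,r)$-four-arm point.
\item[(b)] If a nodal arc crosses $\Ann(x;16r,32r)$, then $\|f_r(x+r\,\cdot)\|_{C^5(B_{10^5})}\le K_1$.
\item[(c)] On $\Ann(x;10r,10^5r)$, we have $|f_{r',r}|\le K_2$, the field $f_{\iota,r'}+K_2$ has a positive net of mesh $r'$, and $f_{\iota,r'}-K_2$ has a negative one. Also $|W(v)|\le K_2$ for each shift $v$ adding $\kappa_{r'}*\one_Q$, with $Q$ a square of the $r'$-grid in this annulus.
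\end{enumerate}
If $|x-x_0|\le5r$, this event is $\F(x_0,r)$-measurable. Given $\F(x_0,2^{20}r)$ with $G(x_0,2^{20}r)$ bounded, its failure probability is arbitrarily small if we choose $K_1$ large, $\delta$ small, and then $K_2$ large. This follows from \eqref{eq:pin} and Propositions \ref{prop:cross} and \ref{prop:four}.

Let $\eta'>0$. Apply Lemma \ref{lem:scales}(2) and a union bound over $x_0\in2^{-2J}\Z^2$. With probability tending to one as $J\to\infty$, every point of $\frac12\sB$ is within $4r$ of a bad point for at most $\eta'J$ scales. Given $X[0,\tau]$, the point $X_{\tau_0}$ is within $r$ of $w$ with probability at least $c(L)$. Hence, for large $J$,
\begin{equation}\label{eq:bad}
\limsup_{a,\iota\to0}\frac1J\sum_j\P[\mathcal D_j,\ x\text{ bad}]\le C(L)\eta'.
\end{equation}

\smallskip\noindent\emph{Step 3: attaching the reference cluster.}
Fix the values of $x$ and $e$. The event $\mathcal D_j$ with these values, the value $H(X_\tau)$, and conditions (a) and (b) do not involve the noise in $B(y,1000r)\times(0,r)$. Indeed, $\A$ and $H$ are determined by the noise affecting a small neighborhood of $\A$.

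When (b) holds, apply Lemma \ref{lem:shift}, rescaled, to a cutoff of $-f_r$. It gives a shift $v_1$ of this noise, of bounded norm and depending only on $f_r$. The resulting field $f''$ equals $f$ outside $B(y,500r)$, satisfies $|f''-f|\lesssim K_1$, and is within $O((\iota/r)^3)$ of $f_{\iota,r}$ on $B(y,300r)$.

Define $\Gamma''$ and $\Xi''$ using $f''$. We claim that $\Xi''-\Xi\to0$ in probability on $\mathcal G$. The existence of either circuit is a monotone event. So is the event that a given square of side $2^{-3n}$ meets a positive cluster of $B(y,300r)$ containing a circuit of the first kind. By monotonicity and \eqref{eq:CM}, each such event differs for the two fields with probability $O((\iota/r)^3)$. Thus, with probability $1-o(1)$, the distances to the two clusters from outside differ by $O(2^{-3n})$. For $n<i\le2n$, the two Brownian stopping points at distance $2^{-i}$ are then within $2^{-i-n/2}$ of each other, except with probability $O(2^{-n/2})$. The fields in \eqref{eq:H} are bounded by $n^2$ and have gradient at most $n^22^i$, with probability $1-o(1)$. The claim follows.

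Suppose, by symmetry of the argument, that $H(X_\tau)>b(r)+\eta$. Conditionally on the remaining noise, the following hold with probability at least $c_1=c_1(\delta_1)>0$, provided $\delta$ is small and $K_3$ is large.
\begin{enumerate}
\item[(d)] The event $\mathcal G$ holds for $f''$, and $\Xi''\le b(r)+\eta/10$.
\item[(e)] Some line parallel to $e$, within $10r$ of $y$, has no $(10\delta r,r)$-four-arm point of $f''$ in $B(y,200r)$.
\item[(f)] $|W(v_1)|\le K_3$.
\end{enumerate}

Assume (a)--(f). Starting from its point furthest in direction $e$, follow the circle in (a) until first reaching distance $\delta r$ from $\A$, at a point $p_1$. Similarly, follow the line in (e) in direction $e$ until first reaching distance $\delta r$ from $\Gamma''$, at a point $p_2$. Join these two routes inside $B(X_\tau,Lr)$, staying within $50r$ of the segment $[x,y]$. This gives a path $\Sigma$ from $p_1$ to $p_2$, at distance at least $\delta r$ from $\A\cup\Gamma''$, inside $\Ann(x;15r,2\cdot10^4r)$, and at distance at least $50r$ from $z'$.

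Let $\mathsf P$ be the union of the $r'$-squares within $\delta r/8$ of $\Sigma$ or within $2\delta r$ of $p_1$ or $p_2$. Let $\mathsf N$ be the union of those at distance between $\delta r/4$ and $\delta r/2$ from $\Sigma$ and at least $3\delta r$ from both endpoints. Use a second shift to form
\[
f'=f''+K_4\,\kappa_{r'}*(\one_{\mathsf P}-\one_{\mathsf N}),
\]
where $K_4$ is a large constant depending on $K_1,K_2$. By (b) and (c), $f'$ has a positive net in $\mathsf P$ and a negative net in $\mathsf N$, away from their boundaries. Let $\A',H'$ be the objects $\A,H$ for $f'$. We claim that
\begin{equation}\label{eq:join}
\A\cup\Gamma''\subset\A'\subset\A\cup\Gamma''\cup\{\dist(\cdot,\Sigma)\le r\}.
\end{equation}
The first inclusion holds because the field was not lowered on $\A\cup\Gamma''$, and the positive net joins these sets. For the second, take an $f'$-positive path from $\partial\sB$ to a point at distance more than $r$ from $\Sigma$. If it avoids the region where the second shift is positive, it lies in $\A$. Otherwise its part after the last visit to that region is $f''$-positive. The negative net forces this part through $B(p_i,10\delta r)$ for some $i$. Since $p_i$ is not a four-arm point, the path ends in $\A\cup\Gamma''$.

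\smallskip\noindent\emph{Step 4: summing over scales.}
Assume also that the bound $K_*\le K$ holds for the fields involved. By \eqref{eq:compare}, \eqref{eq:join} and Beurling's estimate,
\[
|H'(X_\tau)-H(X_\tau)|\lesssim KL^{-1/2},\qquad|H'(z')-\Xi''|\lesssim K\delta_1^{1/2}.
\]
These are the errors used to choose $L$ and $\delta_1$. Consequently $|H'(X_\tau)-H'(z')|\ge\eta/2$.

Let $\mathcal O_j$ be the event that $K_*\le K$ and that $H(X_t)$ varies by at least $\eta/3$ between $\tau_{2Lr}$ and $\tau_{\delta_1r/2}$. On $\{K_*\le K\}$ this process is a bounded martingale, and each such time interval overlaps boundedly many others. Doob's inequality gives
\begin{equation}\label{eq:osc}
\sum_j\P[\mathcal O_j]\le C(\eta).
\end{equation}

The path $X[0,\tau]$ stays at distance at least $Lr/2$ from $\A'$. After $\tau$, with probability at least $c(\eta)$, it closely follows the segment to $z'$ and then hits $\A'$ within $10^5r$ of $x$. It then realizes $\mathcal O_j$ for the field $f'$.

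For each $x$ there are boundedly many choices of $e,\mathsf P,\mathsf N$. For each choice, the total shift $v$ depends only on noise that is not shifted. Both $\|v\|$ and $|W(v)|$ are bounded, by (c) and (f). Apply \eqref{eq:CM} conditionally on the unshifted noise, and sum over these choices and over $x$. The events $\{|X_{\tau_0}-x|\le10^5r\}$ have bounded overlap, so
\[
c_1\P[\mathcal D_j]-\P[\mathcal D_j,\ x\text{ bad}]\le C\,\P[\mathcal O_j]+o(1),
\]
with $C$ independent of $j$ and $J$. The term $o(1)$ accounts for failures of $K_*\le K$; for the shifted fields it is controlled by the same use of \eqref{eq:CM}. Choose $\eta'$ small in \eqref{eq:bad}, and then $J$ large in \eqref{eq:osc}. This proves \eqref{eq:goal}.

\smallskip\noindent\emph{Step 5: conclusion.}
Eventually, at least three quarters of the scales have $\P[\mathcal D_j]\le\eta^2$. For these, optional stopping and Markov's inequality give
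\[
\P\big[\dist(z,\A)\ge\rho,\ |H(z)-b(r)|>2Kp(z)+3K\eta\big]\le\eta+o(1).
\]
In the particular case $g=0$, $\sB=B_1$, $z=0$, the event $\{\dist(0,\A)\ge1/10,\ p(0)=0\}$ has uniformly positive probability, by nets. Let $-\lambda$ be a conditional median of $H(0)$ on this event. Then $|b(r)+\lambda|\le3K\eta$ for at least three quarters of the scales. For any other $\sB,g,z$, choose a scale that works in both cases. Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of \eqref{eq:gap} with $\lambda=\lambda(a,\iota)$]
Choose $\rho_3\ll\rho_2\ll\rho_1\ll\rho$. Run $X$ from $z$ until time $\tau_{\rho_3}$ relative to $\N$. Let $x$ be its position, and let $w\in\N$ be closest to $x$. Points $w$ away from $\supp\chi$ contribute a negligible amount.

By Proposition \ref{prop:four}, with high probability the $(\rho_2,\rho_1/10)$-four-arm points are covered by $\rho_2^{-1/8}$ discs of radius $\rho_2^{1/2}$. By Beurling's estimate, the probability that $w$ is such a point, or lies within $3\rho_1$ of the endpoint of $\N$, is then $O(\rho_2^{1/8}+\rho_1^{1/2})$, uniformly in $z$. Lemma \ref{lem:bound} allows us to discard these cases.

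Choose a disc $\sB$ of radius $\rho_1$ from a fixed finite family, with $w\in\frac1{10}\sB$. The arc of $\N$ through $w$ contains a nodal crosscut of $\sB$, and no other nodal crosscut meets $B(w,\rho_2)$. Suppose $x$ is on its negative side. On that side, near $w$, the distances to $\N$ and to $\A$ agree. So \eqref{eq:compare} shows that $H_\N[\chi](x)$ is close to $\chi(w)H(x)$.

Apply Lemma \ref{lem:const} at finitely many points, and use the gradient bound for bounded harmonic functions. With high probability, $H(x)$ is close to $-\lambda$ for all such $x$. On the positive side, replacing $f$ by $-f$ gives $+\lambda$. Finally, Brownian motion from $x$ hits the same side, close to $w$, with high probability. Averaging over $x$ proves the claim.
\end{proof}

\subsection{The value of the gap}
Pass to a subsequence along which $\lambda(a,\iota)$ converges, and call the limit $\lambda$. We show that $\lambda=\pi/2$, which completes the proof of Proposition \ref{prop:gap}.

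Take $f=f_{\iota,\infty}-\bar f$, where $\bar f$ is the average of $f_{\iota,\infty}$ on $\partial B_{10}$. Given $\F(0,1)$, this is a local field, and $\|g\|_{C^5(B_2)}$ has uniformly Gaussian tails. Thus \eqref{eq:gap} applies, and holds in $L^2$ by Lemma \ref{lem:bound}.

Write $H_D=H_{D^c}[1]$. Let $D'\subset D\subset B_1$ be simply connected stopping domains. Let $z,E$ be determined outside $D$, with $\dist(z,\partial D')$ bounded below on $E$. Lemma \ref{lem:markov} and \eqref{eq:dual} give, for $\Delta=H_{D'}(z)-H_D(z)$,
\begin{equation}\label{eq:mart}
\E[\Delta;E]=o(1),\qquad\E[\Delta^2;E]=\E\Big[\log\frac{\CR(z,D)}{\CR(z,D')};E\Big]+o(1),
\end{equation}
where $\CR$ is conformal radius. Indeed, the logarithm is the logarithmic energy of the difference of the two harmonic measures. The smoothing and the stopping at positive distance change this energy by $o(1)$, by Beurling's estimate.

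\smallskip\noindent\emph{The sign.}
Let $D$ be the component of $0$ after removing from $B_1$ the closures of the negative components touching $\partial B_1$. The event $E=\{B_{1/2}\subset D\subset B_{7/8}\}$ has uniformly positive probability, by nets. On $E$, the boundary $\partial D$ is a nodal loop with positive inner side. Remove also the closure of the positive cluster along it, let $D'$ be the resulting component of $0$, and put $E'=E\cap\{B_{4r}\subset D'\}$. Lemma \ref{lem:markov} and \eqref{eq:gap} yield
\[
\E[f_r(0);E\setminus E']=\lambda\big(\P[E]+\P[E']\big)+o(1).
\]
On $E\setminus E'$, a positive path crosses $\Ann(0;4r,8r)$. So by \eqref{eq:pin}, $f_r(0)\ge-Y'$, where $Y'$ is bounded in $L^2$, uniformly in $r$ as $a,\iota\to0$. The left side is thus at least $-\E[Y';|f_r(0)|\le Y']$. This tends to zero as $r\to0$, because the variance of $f_r(0)$ diverges. Hence $\lambda\ge0$.

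\smallskip\noindent\emph{An exploration.}
Follow the nodal lines starting from $\partial B_1$, one at a time in angular order, until one first reaches $\partial B_\rho$, at a point $x$. Let $\N$ be the explored set together with $\partial B_1$. Let $D$ be the component of $B_1\setminus\N$ containing $B_\rho$. Let $E$ be the event that $x$ exists and that $\N\cap B(x,\delta_0)$ lies in the part $\gamma_0$ of the current line after its last visit to $\partial B(x,1/20)$. By nets and Proposition \ref{prop:four}, we can fix $\delta_0$, and choose a deterministic $\rho\in[0.5,0.6]$, so that $\P[E]\ge c$. Write $\bar\E$ for expectation given $E$.

Map $D$ conformally onto the upper half-plane by $\Psi$, with $\Psi(x)=0$ and $\Psi(0)=iC_0$. If $C_0=C_0(\delta_0)$ is large, the unit half-disc corresponds to a subset of $B_{3/4}$, and $[-1,1]$ corresponds to parts of the two sides of $\gamma_0$. To see this, consider the arcs of $\partial B(x,u)\cap D$ that meet $B_\rho$, for $u\in[\delta_0/4,\delta_0/2]$. They end on $\gamma_0$ and cut off regions inside $B(x,1/20)$. They also separate the origin from the radial segment of length $\delta_0/8$ ending at $x$, whose other endpoint is at bounded hyperbolic distance from the origin. Their modulus is bounded below, so the image of the outermost arc stays at distance $cC_0$ from $0$.

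Continue the current line. Its image is a Loewner chain $(g_t)$ with driving function $V$. For small fixed $\delta$, stop when $t=\delta^2$ or $|V_t|=\delta$. Denote the final values by $t,V$, and the remaining domain by $D'$. The hull has diameter of order $\delta$. We test \eqref{eq:mart} at $z=\Psi^{-1}(\zeta)$, where $\zeta=is$ or $\zeta=se^{i\pi/4}$, with $s=\sqrt\delta$.

\smallskip\noindent\emph{The contribution of the outer boundary.}
Take $0\le\chi\le1$, equal to one on $B_{7/8}$ and supported in $B_{15/16}$. By \eqref{eq:gap},
\[
H_D(z)=\lambda E_z[\chi(X_{\tau_0})\sgn]+\mathcal R(z)+o(1),\qquad\mathcal R=H_\N[1-\chi].
\]
Let $\mathcal R_j$ be the $j$th term of the average defining $\mathcal R$, and put $K'=n^{-1}\sum_j\sup_{B_{3/4}}|\mathcal R_j|$. We claim that $\E K'^2\lesssim1$.

The function $|\mathcal R_j|$ is subharmonic in $B_{7/8}$, so its supremum is controlled by its integral there. By Lemma \ref{lem:bound}, it suffices to bound each term of $H_D(z)$ in $L^2$, uniformly for $z\in B_{7/8}$. Lemma \ref{lem:markov}, applied to the pair $B_1\supset B_1\setminus\N$, bounds the second moment of the $j$th term by a constant times $1+\E\log^+(1/(2^{-j}\vee\dist(z,\N)))$. This is bounded, by Lemma \ref{lem:two}.

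Each $\mathcal R_j$ vanishes near $\gamma_0$. Hence $|\mathcal R_j\circ\Psi^{-1}(\zeta')|\lesssim\im\zeta'\,\sup_{B_{3/4}}|\mathcal R_j|$ for $|\zeta'|\le1/2$. Also, the expected imaginary part of the point where Brownian motion from $\zeta$ hits the hull or the real line is $\im\zeta-\im g_t(\zeta)=O(t/s)$. Continuing the line therefore changes $\mathcal R(z)$ by $O(K'(t/s+o(1)))$. The same argument applies to the boundary values of $\chi\sgn$ outside $[-1,1]$. Up to a sign fixed by the orientation of the line, we obtain
\begin{equation}\label{eq:Delta}
\Delta=\frac{2\lambda}\pi\big(\arg(g_t(\zeta)-V)-\arg\zeta\big)+O\big((1+K')t/s\big)+o(1),
\end{equation}
where the last term tends to zero in $L^2$.

\smallskip\noindent\emph{The gap is not zero.}
Suppose $\lambda=0$. Divide the continuation into $m$ steps, each of capacity time at most $\delta^2/m$. Estimate \eqref{eq:Delta} holds for each step, since the suprema of the intermediate $\mathcal R_j$ at most double. Summing the second identity in \eqref{eq:mart}, and letting $m\to\infty$, shows that $t\to0$ in probability on $E$.

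The image of the new arc then has diameter of order $\delta$ and height $o(1)$. By Beurling's estimate, the arc itself has diameter bounded below and stays within $o(1)$ of $\N$. Away from $x$, it therefore contains a connected set of $(o(1),c)$-four-arm points with diameter bounded below. This contradicts Proposition \ref{prop:four}. So $\lambda>0$.

\smallskip\noindent\emph{The expansion.}
The Loewner equation gives
\[
\arg(g_t(\zeta)-V)-\arg\zeta=\im\Big(-\frac V\zeta+\frac{2t-V^2/2}{\zeta^2}\Big)+O(\delta^{3/2}),
\]
and at $\zeta=is$ the logarithm in \eqref{eq:mart} equals $4t/s^2+O(\delta^{3/2})$. Use the first identity in \eqref{eq:mart} at both test points, and the second at $is$. In the limit $a,\iota\to0$,
\[
\bar\E V^2=4\bar\E t+O(\delta^{5/2}),\qquad(2\lambda/\pi)^2\,\bar\E V^2=4\bar\E t+O(\delta^{5/2}).
\]
Since $t+V^2\ge\delta^2$, letting $\delta\to0$ gives $\lambda=\pi/2$.\qed

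\section{The one-arm probability}\label{sec:arm}

Fix $\gamma>0$ with $\gamma\ne\sqrt{\pi/2}$, and set
\[
\nu=1-\gamma\sqrt a,\qquad\Lambda=\gamma\sqrt{\pi/2},\qquad\varrho=2^{a\nu/2}.
\]
The excluded value of $\gamma$ corresponds to $\Lambda=\pi/2$, $\nu=\beta(a)$ and $a\nu/2=\mu(a)$.

\subsection{The eigenfunction}
The function
\[
\Phi(x)=\int_0^\infty\big(1-e^{-xt-t^2/2}\big)t^{-\nu-1}\,dt
\]
is increasing, and integration by parts gives $\Phi''-x\Phi'+\nu\Phi=0$. As $\nu\uparrow1$, we have $\Phi(0)\to\sqrt{\pi/2}$ and $\Phi'(0)=(1-\nu)^{-1}+O(1)$. Also $|\Phi''|\lesssim1$ on $[0,\infty)$. Define
\[
\psi(x)=\frac{\Phi(\sqrt a\,x)}{\sqrt a\,\Phi'(0)}\quad(x\ge0),\qquad\psi(x)=\psi(0)+x\quad(x<0).
\]
Then $\psi$ is $C^1$, increasing and concave, with $\psi'(0)=1$ and $|\psi''|\lesssim a$. As $a\to0$,
\begin{equation}\label{eq:psi}
|\psi(x)-x-\Lambda|\le o(1)(1+|x|)^2.
\end{equation}
The expression $\frac12\psi''-\frac a2x\psi'+\frac{a\nu}2\psi$ vanishes for $x>0$, and is $O(a(1+|x|))$ for $x<0$.

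\subsection{Survival and killing}
Let $\eta\in(0,1)$ be small. Take $R$ large and $h\le0$ with $|h|R^{a/2}\le\eta$. Signs now refer to $\varphi-h$. Let $D$ be the component of $0$ after removing from $B_R$ the closures of the positive components touching $\partial B_R$. It is a stopping domain. Put $r_i=2^{-i}R$, and
\[
\F_i=\F(0,r_i),\qquad G_i=G(0,r_i),\qquad S_i=r_i^{a/2}f_{r_i,\infty}(0),
\]
\[
A_i=\{\dist(0,D^c)<4r_i\}\in\F_i,\qquad E_i=A_i\setminus A_{i+1}.
\]
We consider only indices with $r_i\ge r_*$, where the large constant $r_*$ is chosen below.

The sequence $S_i$ is the stationary Ornstein--Uhlenbeck process from the introduction, observed at times $i\log2$, and its next innovation is independent of $\F_i$. With $\omega(x)=(1+x^+)^{-3}$, It\^o's formula gives
\begin{equation}\label{eq:ito}
\big|\varrho\,\E[\psi(S_{i+1})\mid\F_i]-\psi(S_i)\big|\lesssim a\big(\omega(S_i)+S_i^-\big).
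\end{equation}
Define
\[
w_i=\E[\omega(S_i)e^{G_i};A_i],\qquad p_I=\varrho^I\P[A_I],\qquad Q_I=p_I+\sum_{i<I}\varrho^{i+1}\P[E_i].
\]
Note that $Q_0=1$ and $Q_{I+1}-Q_I=(\varrho-1)p_I$, so $Q_I\le Q_{I+1}\le\varrho Q_I$. All errors will be bounded by the $w_i$. The next lemma compares these with the probability of being killed.

\begin{lemma}\label{lem:harnack}
We have $\sum_{i<I}\varrho^iw_i\lesssim Q_I$.
\end{lemma}
\begin{proof}
Put $w_i^0=\E[\omega(S_i);A_i]$. By \eqref{eq:G},
\[
w_{i+1}\lesssim\E[\omega(S_i)e^{G_i/\sqrt2};A_i],\qquad\text{so}\qquad w_{i+1}\le\tfrac14w_i+Cw_i^0.
\]
Since $w_0\lesssim1$, we get $\sum_{i<I}\varrho^iw_i\lesssim1+\sum_{i<I}\varrho^iw_i^0$.

Let $u(x)=(1+x^+)^{-1}$ and $u_i=\E[u(S_i);A_i]$. For $S_i$ above a constant $x_0$, Taylor expansion gives $\E[u(S_{i+1})\mid\F_i]\ge u(S_i)+c\omega(S_i)$; the drift towards zero only helps. Therefore
\[
cw_i^0\le u_{i+1}-u_i+C\,\P[A_i,S_i\le x_0]+\P[E_i].
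\]
If $S_i\le x_0$ and $G_i\le K$, then by \eqref{eq:RSW} and a shift, $\Ann(0;r_i,2r_i)$ contains a negative circuit with conditional probability at least $c_K$. Hence
\[
\P[A_i,S_i\le x_0]\le c_K^{-1}\big(\P[E_i]+\P[E_{i+1}]\big)+Ce^{-K}w_i.
\]
Multiply by $\varrho^i$ and sum. We have $\sum_{i<I}\varrho^i(u_{i+1}-u_i)\le p_I$, and for large $K$ the last term is absorbed.
\end{proof}

We need three tail bounds. For $l\ge3$ and $i\ge l+3$,
\begin{align}
\E[S_i^-;A_i]&\lesssim w_{i-2},\label{eq:t1}\\
\E[(1+|S_{i+1}|)^4;E_i]&\lesssim w_{i-3},\label{eq:t2}\\
\P[E_i,\ D\not\subset B_{r_{i-l}}]&\lesssim2^{-cl}w_{i-l},\label{eq:t3}
\end{align}
with constants independent of $l$.

On $A_i$, a positive path crosses $\Ann(0;4r_i,8r_i)$. So \eqref{eq:pin} gives $S_{i-2}\ge-Y(0,r_{i-2})-1$. Together with \eqref{eq:Y} and the Gaussian tails of the two following innovations, this proves \eqref{eq:t1}.

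On $E_i$, a nodal arc crosses $\Ann(x;r_i/2,r_i)$ for one of boundedly many points $x\in B_{5r_i}$. By \eqref{eq:pin} and \eqref{eq:Y}, for each fixed $k\ge3$ and $p$,
\begin{equation}\label{eq:near}
|S_{i-k}|+|S_{i+1}|\le Y'\ \text{ on }E_i,\qquad\E[Y'^p\mid\F_{i-k}]\lesssim(1+G_{i-k})^p.
\end{equation}
Taking $k=3$ proves \eqref{eq:t2}.

On the event in \eqref{eq:t3}, a nodal arc joins $B_{4r_i}$ to $\partial B_{r_{i-l}}$. Given $\F_{i-l}$, this has probability $O(((1+G_{i-l})2^{-l})^\alpha)$ by Lemma \ref{lem:two}. It also bounds $|S_{i-l}|$ as in \eqref{eq:near}, with constants independent of $l$. Cauchy--Schwarz proves \eqref{eq:t3}.

\begin{lemma}\label{lem:kill}
Given $\eta$, there are $l$ and $r_*$ such that, for all small $a$ and $i\ge l+3$,
\[
\Big|\E[\psi(S_{i+1});E_i]-\big(\Lambda-\tfrac\pi2\big)\P[E_i]\Big|\le C\eta\,(w_{i-3}+w_{i-l}+w_{i-l-1}),
\]
where $C$ does not depend on $\eta$.
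\end{lemma}
\begin{proof}
By \eqref{eq:psi} and \eqref{eq:t2}, it suffices to bound $\E[S_{i+1}+\pi/2;E_i]$. By \eqref{eq:t2}, \eqref{eq:t3} and Cauchy--Schwarz, we can fix $l$ and replace $E_i$ by $E_i'=E_i\cap\{D\subset B_{r_{i-l}}\}$.

Put $k=i-l-1$, and rescale $\varphi-h$ so that $r_k=1$. Call the result $f$; its cutoff is at most $1/r_*$. On $E_i'$, the boundary of $D$ is a nodal loop with negative inner side, and $B_{2^{-l}}\subset D\subset B_{1/2}$. With $r=2^{-l-2}$,
\[
S_{i+1}=r^{a/2}f_r(0)+O(\eta),
\]
and $r^{a/2}\to1$. So \eqref{eq:t2} allows us to replace $S_{i+1}$ by $f_r(0)$.

The event $E_i'$ is determined outside $D$. Lemma \ref{lem:markov} is exact, however small the probability of this event. Together with \eqref{eq:dual}, it gives
\[
\big|\E[f_r(0)+\pi/2;E_i']\big|\le\E[\mathcal E;E_i'],\qquad\mathcal E=|H_D(0)+\pi/2|+Ca(G_k+\Upsilon).
\]
Condition on $\F_k$. By Lemma \ref{lem:bound}, the conditional $L^2$ norm of $\mathcal E\one_{E_i'}$ is $O(1+G_k)$. If $|S_k|+G_k>M$, then Cauchy--Schwarz and \eqref{eq:near} bound its conditional mean by $C_lM^{-1}\omega(S_k)e^{G_k}$. Choose $M$ so that $C_lM^{-1}\le\eta$. If $|S_k|+G_k\le M$, the conditional mean tends to zero uniformly as $a\to0$ and $r_*\to\infty$, by Proposition \ref{prop:gap}. It is then also at most $\eta\,\omega(S_k)e^{G_k}$. Integrating over $A_k\supset E_i'$ proves the lemma.
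\end{proof}

\subsection{Proofs of the main results}
Let $N_i=\E[\psi(S_i);A_i]$ and $i_0=l+3$. By \eqref{eq:ito} and \eqref{eq:t1},
\[
\varrho^{i+1}N_{i+1}=\varrho^iN_i-\varrho^{i+1}\E[\psi(S_{i+1});E_i]+O(a)\varrho^i(w_i+w_{i-2}).
\]
Take $a$ small enough that $\varrho^{i_0}\le2$. Summing, and using Lemmas \ref{lem:harnack} and \ref{lem:kill}, we find
\begin{equation}\label{eq:main}
\varrho^IN_I+\big(\Lambda-\tfrac\pi2\big)(Q_I-p_I)=\varrho^{i_0}N_{i_0}+O(1)+O(\eta)Q_I.
\end{equation}
Fix $\eta$ so that the last error is at most $\frac12|\Lambda-\frac\pi2|Q_I$.

The variable $S_{i_0}$ has variance $1/a$, so $N_{i_0}\lesssim a^{-1/2}$. Also $N_{i_0}\to\infty$ as $a\to0$, uniformly in $R$. Indeed, its negative part is bounded by \eqref{eq:t1}. The event $\{S_{i_0}\ge a^{-1/2}\}$ has uniformly positive probability, and on it $A_{i_0}$ holds with probability tending to one, by Proposition \ref{prop:cross}.

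\begin{proof}[Proof of Theorem \ref{thm:arm}]
Choose $I$ with $r_I\in[r_*,2r_*)$. Then $\varrho^{-I}$ has order $R^{-a\nu/2}$.

Suppose first that $\Lambda<\pi/2$, and take $h=0$. For small $a$, \eqref{eq:main} gives $\varrho^IN_I+\frac\pi2p_I\ge1$. Hence $\E[1+|S_I|;A_I]\gtrsim\varrho^{-I}$. Since $S_I$ is Gaussian, $\P[A_I]\ge c(a)\varrho^{-I}/\sqrt I$. Intersect $A_I$ with the event that $\varphi>0$ on $B_{8r_*}$, which has positive probability. Positive association gives
\[
\pi(R)\ge c(a)R^{-a\nu/2}(\log R)^{-1/2}.
\]

Suppose next that $\Lambda>\pi/2$. For small $a$, we have $\psi(x)-(\Lambda-\pi/2)\ge-x^-$ for all $x$. By \eqref{eq:t1} and \eqref{eq:main},
\[
Q_{I'}\lesssim a^{-1/2}+\varrho^{I'}w_{I'-2}\qquad(i_0\le I'\le I).
\]
Average over the last $m$ values of $I'$, where $m$ is a large constant and $a$ is small enough that $\varrho^m\le2$. Lemma \ref{lem:harnack} gives $Q_I\lesssim a^{-1/2}+Q_I/m$, and so $Q_I\lesssim a^{-1/2}$. Therefore
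\begin{equation}\label{eq:upper}
\P\big[B_1\overset{\varphi>h}{\longleftrightarrow}\partial B_R\big]\le\P[A_I]\le C(a)R^{-a\nu/2}\qquad\text{whenever }|h|R^{a/2}\le\eta.
\end{equation}
Taking $\gamma$ sufficiently close to $\sqrt{\pi/2}$, from below and from above, proves the theorem. Bounded values of $R$ only affect the constants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}]
For the upper bound, apply \eqref{eq:upper} with $R=(\eta/|h|)^{2/a}$. It gives $\theta(h)\le C(a)|h|^\nu$ for $\gamma>\sqrt{\pi/2}$.

For the lower bound, put $R=2|h|^{-2/a}$. For $k\ge0$, consider the event that $\{\varphi>h\}$ contains a circuit in $\Ann(0;2^{k-1}R,2^kR)$ and a crossing of $\Ann(0;2^{k-1}R,2^{k+1}R)$. By \eqref{eq:RSW}, its probability is uniformly positive. By scaling, Proposition \ref{prop:cross} and the Gaussian tails of the coarse field, it is also at least $1-C(a)\exp(-c(a)2^{ka/2})$. The product of these probabilities is therefore at least $c(a)>0$. Together with an arm from $B_1$ to $\partial B_R$, these events connect $B_1$ to infinity. Positive association gives $\theta(h)\ge c(a)\pi(R)$, and Theorem \ref{thm:arm} completes the proof.
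\end{proof}

\end{document}
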